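# Naive comprehension is inconsistent in Łukasiewicz logic, and over every chain of truth values

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1957 Skolem proposed infinite-valued Łukasiewicz logic as a setting in which unrestricted comprehension might be consistent. We prove that it is inconsistent there. In every $[0,1]$-valued structure, the truth values of the comprehension axioms have infimum at most $1/2$, and this bound is sharp. The obstruction extends to every bounded chain of truth values with an implication satisfying two minimal conditions. In particular, comprehension derives a contradiction in the predicate calculi MTL∀, BL∀ and Ł∀. No extensionality, induction, abstraction terms or infinitary rules are used. The proof reconstructs Mundici's good sequences inside a supposed model and then translates them by one unit.

## 1. Introduction

### The problem

The comprehension scheme consists of the sentences

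$$
\forall y_1\dots\forall y_n\,\exists a\,\forall x\,\bigl(x\in a\leftrightarrow\varphi(x,y_1,\dots,y_n)\bigr),\tag{Comp}
$$

where $\varphi$ is any formula in the language $\{\in\}$ in which $a$ is not free. In Łukasiewicz logic, formulas take values in the MV-algebra $[0,1]$, with

$$
\neg u=1-u,\qquad u\oplus v=\min(1,u+v),\qquad u\to v=\neg u\oplus v,\qquad u\leftrightarrow v=1-|u-v|.
$$

The quantifiers are supremum and infimum. Russell's argument only produces a solution of $u=\neg u$, and $1/2$ is such a solution. *Skolem's problem* asks whether the whole scheme is consistent in this logic. The theory is also called Cantor–Łukasiewicz set theory. Algebraically, the question is whether its Lindenbaum MV-algebra is nontrivial.

Our starting point is the relation between MV-algebras and lattice-ordered abelian groups, studied by Caramello and Russo [2, 3]. They show that the equivalences of Mundici and of Di Nola–Lettieri are Morita-equivalences but not bi-interpretations. In Mundici's case, recovering the positive cone of the group from the MV-algebra requires *good sequences* of unbounded length (see [5, Ch. 2] and [3, §7]).

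This gap is what makes Skolem's proposal plausible. Perfect MV-algebras have no solution of $u=\neg u$ (axiom P.4 of [3]), and the positive cone of $\mathbb R$ has no solution of $u=u+1$. In contrast, every continuous self-map of $[0,1]^n$ has a fixed point. We show that comprehension closes the gap: it defines enough of the positive cone to express translation by $1$.

### Previous results

Comprehension is inconsistent in each finite-valued Łukasiewicz logic (Moh [17]). For the infinite-valued logic the following was known.

- Skolem [19] proved consistency for quantifier-free $\varphi$, using Brouwer's fixed point theorem.
- Chang [4] proved consistency for $\varphi$ without parameters. Chang [4] and Fenstad [7] also treated classes of formulas in which the positions of certain variables are restricted.
- White [21] published a consistency proof for the full scheme in 1979. Terui later found a gap in it; see the account in [13].
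- Hájek [11] proved that adding natural numbers with an induction scheme gives a contradiction. Yatabe [22] gave a shorter proof.
- In 2026 Terui [20] proved the consistency of a further fragment, and recorded that the full problem was still open.

Full comprehension is consistent in the weaker logics obtained by dropping contraction from the classical or intuitionistic sequent calculus (Grišin [9]; see also [20]).

There is a parallel question about truth. In Łukasiewicz logic, Peano arithmetic with the T-scheme for all *sentences* is consistent (Hájek, Paris and Shepherdson [12]), although it is ω-inconsistent (Restall [18]).

### New results

**Theorem A.** *In every $[0,1]$-valued structure, the infimum of the Łukasiewicz truth values of the instances of* (Comp) *is at most $1/2$. In particular,* (Comp) *has no model. On the other hand, there is a structure in which every instance has value strictly greater than $1/2$.*

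**Theorem B.** (Comp) *is inconsistent in the predicate calculus* MTL∀ *of monoidal t-norm logic. Hence it is inconsistent in every extension of that calculus, including Hájek's basic logic* BL∀ *and the finitary Łukasiewicz calculus* Ł∀.

So the Lindenbaum MV-algebra of comprehension is trivial, and White's proof cannot be repaired. Formulations with abstraction terms $\{x:\varphi\}$ imply (Comp), so they are inconsistent too.

Theorem B follows from a statement that assumes very little about the logic. An *implication chain* is a linearly ordered set $L$, with least element $0$ and greatest element $1\neq0$, together with a binary operation $\to$ such that

$$
u\le v\ \Longrightarrow\ (u\to v)=1,\qquad\qquad (1\to0)=0 .
$$

No continuity, monotonicity or residuation is required. In an *$L$-structure* the relations take values in $L$. Formulas may use at least $0,1,\to,\wedge,\vee,\exists$, where the last three are evaluated by minimum, maximum and supremum. As usual, we require that the value of every formula exists.

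Call the truth values $0$ and $1$ *sharp*. A function $Q$ is a *copy* of a function $P$ if $Q=P$ at every point where $P$ is sharp.

**Theorem C.** *Let $L$ be an implication chain and $M$ an $L$-structure in any language. There is no formula $E(x,y)$ such that every formula $\varphi(x)$ with parameters has a copy of the form $E(\cdot,a)$ with $a\in M$.*

In §7 we deduce that the consistency theorem of [12] fails for the T-scheme with a free variable.

### Method

Section 3 gives an explicit first-order operator with no fixed point on any discrete order with a first and no last element. Section 4 derives a recursion principle from comprehension. Section 5 uses that principle to interpret a two-valued discrete order, without induction. Section 6 combines these steps, and §7 reduces arbitrary chains to $[0,1]$.

Several ingredients have antecedents.

- Lin and Sternfeld [16] constructed Lipschitz maps without approximate fixed points on noncompact convex sets. Their construction, and the path-following maps of [14], suggested §3.
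- Two-valuedness of Leibniz equality and a recursion theorem are known in the presence of abstraction terms [1, 11]. Our version of recursion uses Lawvere's diagonal argument [15].
- Copies are related to Hanson's excision principle [13].
- The reduction in §7 uses Freyd's coalgebraic description of the unit interval [8].

## 2. Systems of predicates

Write $\wedge$ and $\vee$ for minimum and maximum. For real $u$, put

$$
[u]=\max(0,\min(1,u)),\qquad c(u)=[3u-1].
$$

Thus $c(u)=0$ for $u\le1/3$, and $c(u)=1$ for $u\ge2/3$.

A *system of predicates* on a nonempty set $M$ is a family of functions $M^k\to[0,1]$, for $k\ge0$, called *predicates*. It must contain the constants $0,1$ and be closed under:

- adding, permuting and identifying variables, and substituting elements of $M$ for variables;
- the pointwise operations $\neg$ and $\oplus$;
- taking the supremum over a variable.

The functions defined by formulas with parameters in a $[0,1]$-valued structure form such a system. Every system is closed under $\wedge$, $\vee$ and infima over a variable. By McNaughton's theorem [5], it is also closed under the operations $|P-Q|$ and $[n_0+n_1P_1+\dots+n_sP_s]$, for integers $n_i$.

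A binary predicate $E$ is *universal* if every unary predicate has a copy of the form $E(\cdot,a)$. All our inconsistency results will follow from the next theorem.

**Theorem 2.1.** *No system of predicates contains a universal predicate.*

An *operator* on $k$-ary predicates is a map $X\mapsto\Phi(X)$ given by a fixed expression with $k$ free variables. The expression is built by the operations above from predicates and one $k$-ary letter $X$. If $Y(\mathbf x,y)$ is a predicate, then so is

$$
(\mathbf x,y)\longmapsto\Phi\bigl(Y(\cdot,y)\bigr)(\mathbf x),
$$

as one sees by substituting $Y(\cdot,y)$ for $X$ in the expression.

## 3. Translating good sequences

A *discrete order* will mean a linear order $N$ with a least element $0$, in which every $n$ has an immediate successor $n+1$ and every $n\ne0$ has an immediate predecessor $n-1$. It need not be well ordered.

Call $\xi:N\to[0,1]$ *good* if, for some $k$, we have $\xi(n)=1$ for all $n<k$ and $\xi(n)=0$ for all $n>k$. A copy of a good function is good. For $N=\mathbb N$, the good functions are Mundici's good sequences in $[0,1]$, and $\xi$ represents the nonnegative real number $k+\xi(k)$.

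For an arbitrary $\xi:N\to[0,1]$, define

$$
\delta(\xi)=\inf_{k}\Bigl(\sup_{n<k}\bigl(1-\xi(n)\bigr)\ \vee\ \sup_{n>k}\xi(n)\Bigr),
$$

$$
F(\xi)(n)=\bigl[\,c(\xi(n-1))+c(\xi(n))+c(\xi(n+1))-9\delta(\xi)\,\bigr].\tag{1}
$$

Here an empty supremum is $0$, and $\xi(-1)$ is read as $1$. If $\xi$ is good, then $\delta(\xi)=0$, and $F(\xi)$ is $c\circ\xi$ translated by one unit.

**Lemma 3.1.** *No function $\xi:N\to[0,1]$ is a copy of $F(\xi)$.*

*Proof.* Suppose that $\xi$ is a copy of $F(\xi)$, and put $t=9\delta(\xi)$. We first show that $\xi$ is good.

If $t\ge3$, then $F(\xi)=0$. So $\xi=0$, which is good.

Now let $t<3$. Since $\delta(\xi)<1/3$, there is $k$ such that $\xi(n)>2/3$ for $n<k$ and $\xi(n)<1/3$ for $n>k$. For any such $k$, put $\theta=c(\xi(k))$. Then

$$
F(\xi)(n)=
\begin{cases}
[3-t]& n<k-1,\\
[2+\theta-t]& n=k-1,\\
[1+\theta-t]& n=k,\\
[\theta-t]& n=k+1,\\
0& n>k+1,
\end{cases}\tag{2}
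$$

where the first two cases are absent if $k=0$.

Suppose that $t\le2$. The first value in (2) is $1$. The next three are truncations of numbers that decrease by $1$ at each step, so any value below $1$ is followed only by zeros. Hence $F(\xi)$ is good, and so is $\xi$.

Suppose that $2<t<3$. Then $F(\xi)(n)=0$ for $n\ge k$. Hence $\xi(n)=0$ for $n\ge k$, and $\theta=0$. If $k\neq0$, then (2) gives $F(\xi)(k-1)=0$, contrary to $\xi(k-1)>2/3$. So $k=0$ and $\xi=0$.

Thus $\xi$ is good in all cases, and therefore $t=0$. Apply (2) with a $k$ that witnesses goodness. It gives $F(\xi)(k)=1$, so $\xi(k)=1$ and $\theta=1$. It then gives $F(\xi)(k+1)=1$, so $\xi(k+1)=1$. This contradicts the choice of $k$. ∎

Formula (1) is a fixed expression in $\xi$ and the characteristic function of $\le$, built using $\neg$, $\oplus$ and suprema over $N$. Indeed, the characteristic function $S(n,p)$ of the relation $p=n+1$ is first-order definable from $\le$, and

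$$
\xi(n+1)=\sup_p\bigl(S(n,p)\wedge\xi(p)\bigr),\qquad
\xi(n-1)=\inf_p\bigl(\neg S(p,n)\vee\xi(p)\bigr).
$$

The second expression has the required value $1$ at $n=0$. The bounded suprema in $\delta$ are expressed in the same way.

## 4. Equality, tuples and recursion

Throughout §§4 and 5, suppose that a system of predicates on $M$ contains a universal predicate $E$.

### Equality

Write $x\equiv y$ if $P(x)=P(y)$ for every unary predicate $P$. Put

$$
\operatorname{eq}(x,y)=\inf_a\bigl(1-|E(x,a)-E(y,a)|\bigr).
$$

If $x\equiv y$, then $\operatorname{eq}(x,y)=1$. Otherwise some $P$ takes different values at $x$ and $y$. For suitable integers $n,j$, the predicate $[nP-j]$ takes the value $0$ at one of these points and $1$ at the other. So does any copy of it, and hence $\operatorname{eq}(x,y)=0$.

Every predicate respects $\equiv$ in each argument, since the other arguments can be treated as parameters. The system therefore descends to $M/{\equiv}$, where $E$ remains universal. So we may assume that **$\operatorname{eq}$ is the characteristic function of equality.**

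### Tuples

A *coding* of $M^k$ is a predicate $\pi(z;\mathbf x)$, with $\mathbf x\in M^k$, such that:

- for each $z$, at most one $\mathbf x$ has $\pi(z;\mathbf x)>0$;
- for each $\mathbf x$, at least one $z$ has $\pi(z;\mathbf x)=1$.

**Lemma 4.1.** *For every $k\ge1$ there is a coding of $M^k$. Moreover, there are a coding $\pi_1$ of $M$ and an element $r$ such that $\pi_1(r;x)=0$ for all $x$.*

*Proof.* Put

$$
B(z;x,y)=\Bigl[1-2\sup_u\bigl|E(u,z)-\bigl(\operatorname{eq}(u,x)\vee\operatorname{eq}(u,y)\bigr)\bigr|\Bigr].
$$

By universality, for all $x,y$ there is $z$ with $B(z;x,y)=1$. If $B(z;x,y)>0$, then $E(\cdot,z)$ is at uniform distance less than $1/2$ from the characteristic function of $\{x,y\}$. In that case $z$ determines the set $\{x,y\}$.

It follows that $\pi_1(z;x)=B(z;x,x)$ is a coding of $M$. Choose $r$ with $E(\cdot,r)=0$. Then $\pi_1(r;x)=0$ for all $x$.

Next put

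$$
\pi_2(z;x,y)=\sup_{u,v}\bigl(B(z;u,v)\wedge B(u;x,x)\wedge B(v;x,y)\bigr).
$$

For each $(x,y)$, this equals $1$ at some $z$. If it is positive, then $z$ determines $\{u,v\}$, hence $\{\{x\},\{x,y\}\}$, and hence $(x,y)$. So $\pi_2$ is a coding of $M^2$. Codings of longer tuples are given by

$$
\pi_{k+1}(z;\mathbf x,y)=\sup_v\bigl(\pi_2(z;v,y)\wedge\pi_k(v;\mathbf x)\bigr).\qquad∎
$$

Given a coding $\pi$, put

$$
w(z)=\sup_{\mathbf x}\,[2\pi(z;\mathbf x)-1].
$$

When $w(z)>0$, let $z'$ be the unique tuple with $\pi(z;z')>0$. Every tuple equals $z'$ for some $z$ with $w(z)=1$. Inside expressions we use the abbreviation

$$
P(z',\mathbf y):=\sup_{\mathbf x}\bigl([2\pi(z;\mathbf x)]\wedge P(\mathbf x,\mathbf y)\bigr).\tag{3}
$$

The right side is a predicate, defined for all $z$. When $w(z)>0$, it has the value that the notation suggests, because then $\pi(z;z')>1/2$.

### Recursion

**Lemma 4.2.** *For every operator $\Phi$ on $k$-ary predicates, there is a predicate $P$ that is a copy of $\Phi(P)$.*

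*Proof.* Take a coding $\pi$ of $M^{k+1}$, and put

$$
Y(\mathbf x,y;a)=\sup_z\bigl([2\pi(z;\mathbf x,y)-1]\wedge E(z,a)\bigr).
$$

We claim that every $(k+1)$-ary predicate $Q$ has a copy of the form $Y(\cdot\,;a)$. Choose $a$ so that $E(\cdot,a)$ is a copy of the predicate $z\mapsto Q(z')$. Suppose that $Q(\mathbf x,y)$ is sharp. Then $E(z,a)=Q(\mathbf x,y)$ for every $z$ with $\pi(z;\mathbf x,y)>1/2$. Some such $z$ has $\pi(z;\mathbf x,y)=1$. So $Y(\mathbf x,y;a)=Q(\mathbf x,y)$, which proves the claim.

Now put $P_y(\mathbf x)=Y(\mathbf x,y;y)$ and $Q(\mathbf x,y)=\Phi(P_y)(\mathbf x)$. Choose $a$ so that $Y(\cdot\,;a)$ is a copy of $Q$. Setting $y=a$ shows that $P_a$ is a copy of $\Phi(P_a)$. ∎

## 5. A two-valued discrete order

**Proposition 5.1.** *There are predicates $m(z)$ and $R(x,y)$ with the following properties, where $G=\{z:m(z)>0\}$.*

1. *On $G\times G$, the predicate $R$ is the characteristic function of a total preorder.*
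2. *The associated linear order of equivalence classes is a discrete order.*
3. *Every class contains an element $z$ with $m(z)=1$.*

We regard $z'$ as the parent of $z$ in a tree with root $r$, and define $R$ recursively so that it compares depths. Induction is unavailable, so $R$ may have non-sharp values at elements of infinite depth. To deal with this, we arrange that approximately correct behaviour at a parent forces exactly correct behaviour at its children.

### Two recursive definitions

Fix $\pi_1$ and $r$ from Lemma 4.1. From now on, $w$ and $z'$ refer to this coding. In particular, $w(r)=0$. By Lemma 4.2 and the abbreviation (3), there are predicates $\mu$ and $R$ such that

$$
\begin{aligned}
\mu(z)\quad&\text{is a copy of}\quad \operatorname{eq}(z,r)\vee\bigl(w(z)\wedge c(\mu(z'))\bigr),\\
R(x,y)\quad&\text{is a copy of}\quad \operatorname{eq}(x,r)\vee\bigl(\neg\operatorname{eq}(y,r)\wedge c(R(x',y'))\bigr).
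\end{aligned}
$$

Put $U=\{z:\mu(z)>0\}$ and $U^+=U\setminus\{r\}$. Define the predicates

$$
\alpha=[1-3\mu],\qquad R^0=[1-3R],\qquad R^1=[3R-2].
$$

Then $\alpha=1$ outside $U$, and $R^i=1$ wherever $R=i$. The recursive definitions give the following facts.

- **(a)** $\mu(r)=1$. Also $R(r,y)=1$ for all $y$, and $R(x,r)=0$ for all $x\ne r$.
- **(b)** If $z\in U^+$, then $w(z)>0$ and $\mu(z')>1/3$. In particular, $z'\in U$ and $\alpha(z')=0$.
- **(c)** If $\mu(x)\ge2/3$, there is $z\in U^+$ with $z'=x$ and $\mu(z)=1$.
- **(d)** If $x,y\in U^+$, $i\in\{0,1\}$ and $R^i(x',y')>0$, then $R(x,y)=i$.

For (b), if either inequality failed, the expression defining $\mu(z)$ would be $0$. For (c), choose $z$ with $w(z)=1$ and $z'=x$. For (d), the hypothesis gives $c(R(x',y'))=i$.

### Regular elements

Call $x\in U$ *regular* if it satisfies the following four conditions.

- **(R1)** For all $u\in U$, the pair $(R(u,x),R(x,u))$ is $(1,0)$, $(0,1)$ or $(1,1)$.
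- **(R2)** For all $u,v\in U$, we have $R(u,x)=0$, or $R(x,v)=0$, or $R(u,v)=1$.
- **(R3)** For all $u\in U^+$, the pair $(R(u,x),R(x,u'))$ is $(1,0)$ or $(0,1)$.
- **(R4)** There is $u$ with $\mu(u)=R(u,x)=R(x,u)=1$.

We test these conditions by the predicate $\nu=\nu_1\wedge\nu_2\wedge\nu_3\wedge\nu_4$, where $i,j$ range over $\{0,1\}$ and

$$
\begin{aligned}
\nu_1(x)&=\inf_u\Bigl(\alpha(u)\vee\bigvee_{(i,j)\ne(0,0)}\bigl(R^i(u,x)\wedge R^j(x,u)\bigr)\Bigr),\\
\nu_2(x)&=\inf_{u,v}\bigl(\alpha(u)\vee\alpha(v)\vee R^0(u,x)\vee R^0(x,v)\vee R^1(u,v)\bigr),\\
\nu_3(x)&=\inf_u\Bigl(\alpha(u)\vee\operatorname{eq}(u,r)\vee\bigvee_{i\ne j}\bigl(R^i(u,x)\wedge R^j(x,u')\bigr)\Bigr),\\
\nu_4(x)&=\sup_u\bigl([3\mu(u)-2]\wedge R^1(u,x)\wedge R^1(x,u)\bigr).
\end{aligned}
$$

**Lemma 5.2.**

1. *The root $r$ is regular.*
2. *If $x$ is regular, then $\nu(x)=1$.*
3. *If $x\in U^+$ and $\nu(x')>0$, then $x$ is regular.*

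*In particular, an element of $U^+$ with a regular parent is regular.*

*Proof.* Part 1 follows from (a). Part 2 follows by comparing each condition with the corresponding $\nu_i$, using that $\alpha=1$ outside $U$.

For part 3, let $x\in U^+$ and $\nu(x')>0$. We check the four conditions.

(R1) If $u=r$, the pair is $(1,0)$ by (a). If $u\in U^+$, then $\alpha(u')=0$ by (b). Since $\nu_1(x')>0$, there is $(i,j)\ne(0,0)$ with $R^i(u',x')>0$ and $R^j(x',u')>0$. By (d), the pair is $(i,j)$.

(R2) If $u=r$, then $R(u,v)=1$. If $v=r$, then $R(x,v)=0$. Otherwise $\alpha(u')=\alpha(v')=0$. Since $\nu_2(x')>0$, one of $R^0(u',x')$, $R^0(x',v')$ and $R^1(u',v')$ is positive. Now apply (d).

(R3) Let $u\in U^+$. If $u'=r$, then $R(u',x')=1$, so $R(u,x)=1$ by (d). Also $R(x,u')=0$ by (a). If $u'\ne r$, then $u'\in U^+$ and $\alpha(u')=0$. Since $\nu_3(x')>0$, there are $i\ne j$ with $R^i(u',x')>0$ and $R^j(x',u'')>0$. Applying (d) to $(u,x)$ and to $(x,u')$ gives $R(u,x)=i$ and $R(x,u')=j$.

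(R4) Since $\nu_4(x')>0$, there is $v$ with $\mu(v)>2/3$, $R^1(v,x')>0$ and $R^1(x',v)>0$. By (c), choose $u\in U^+$ with $u'=v$ and $\mu(u)=1$. By (d), $R(u,x)=R(x,u)=1$. ∎

We also record a consequence of (R3) and (R1):

$$
z\text{ regular},\quad u\in U^+,\quad R(u,z)=1\quad\Longrightarrow\quad R(z,u')=0\ \text{ and }\ R(u',z)=1.\tag{4}
$$

### Proof of Proposition 5.1

Let

$$
G=\{z\in U:\ z\text{ is regular, and every }x\in U\text{ with }R(x,z)=1\text{ is regular}\}.
$$

**Step 1: closure properties of $G$.** We have $r\in G$, by (a) and Lemma 5.2.

The set $G$ is downward closed in $U$. To see this, let $z\in G$ and $x\in U$ with $R(x,z)=1$. Then $x$ is regular. If $y\in U$ and $R(y,x)=1$, then (R2) for $x$ gives $R(y,z)=1$, so $y$ is regular. Thus $x\in G$.

The set $G$ is closed under parents. Let $z\in G\setminus\{r\}$. By (R1), $R(z,z)=1$. So (4) gives

$$
R(z,z')=0,\qquad R(z',z)=1,\tag{5}
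$$

and $z'\in G$ by downward closure.

The set $G$ is closed under children in $U^+$. Let $z\in U^+$ with $z'\in G$. Then $z$ is regular by Lemma 5.2. Suppose that $x\in U^+$ and $R(x,z)=1$. The value $R(x',z')$ is sharp by (R1) for $z'$, and it is nonzero by (d). So it is $1$. Hence $x'$ is regular, and so is $x$. Since $r$ is also regular, $z\in G$.

**Step 2: $G$ is the support of a predicate.** Put

$$
g(z)=\bigl(\operatorname{eq}(z,r)\vee\nu(z')\bigr)\wedge\inf_x\bigl(\alpha(x)\vee\neg R(x,z)\vee\nu(x)\bigr).
$$

Suppose that $z\in G$. Then $z=r$ or $z'\in G$, so the first factor is $1$. For every $x$, either $x\notin U$, or $R(x,z)=0$, or $x$ is regular. So the infimum is $1$, and $g(z)=1$.

Conversely, suppose that $z\in U$ and $g(z)>0$. The first factor is positive, so $z$ is regular by Lemma 5.2. Let $x\in U^+$ with $R(x,z)=1$. Then $R(x',z)=1$ by (4), and $\alpha(x')=0$ by (b). The term of the infimum indexed by $x'$ is positive, so $\nu(x')>0$. By Lemma 5.2, $x$ is regular. Hence $z\in G$.

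Thus $g=1$ on $G$ and $g=0$ on $U\setminus G$. The predicate $m=\mu\wedge g$ equals $\mu$ on $G$ and vanishes elsewhere.

**Step 3: the order.** By (R1) and (R2), the restriction of $R$ to $G\times G$ is the characteristic function of a total preorder. By (R4) and downward closure, every class contains an element with $m=1$. By (a), $\{r\}$ is the least class.

Let $z\in G\setminus\{r\}$. By (5), $z'$ is strictly below $z$. If $x\in G$ is strictly below $z$, then $R(z,x)=0$, and (R3) for $x$ gives $R(x,z')=1$. So the class of $z'$ is the immediate predecessor of the class of $z$.

Finally, take any class, and an element $x$ of it with $\mu(x)=1$. By (c) and Step 1, there is $z\in G\setminus\{r\}$ with $z'=x$. The class of $z$ is then the immediate successor of the given class. ∎

## 6. Proofs of Theorem 2.1 and Theorem A

*Proof of Theorem 2.1.* Suppose that a universal predicate exists. Take $m,R,G$ from Proposition 5.1. Let $N$ be the discrete order of classes, and write $\bar z$ for the class of $z\in G$.

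Say that a predicate $Q$ *represents* a function $f:N^k\to[0,1]$ if

$$
Q(z_1,\dots,z_k)=f(\bar z_1,\dots,\bar z_k)\qquad\text{for all }z_1,\dots,z_k\in G.
$$

Then $R$ represents the characteristic function of $\le$. Representation is preserved by $\neg$ and $\oplus$. If $Q$ represents $f$, then $\sup_u(m(u)\wedge Q(u,\cdot))$ represents $\sup_n f(n,\cdot)$. This holds because $m$ vanishes outside $G$ and attains $1$ on each class.

For a unary predicate $X$, define $\xi_X:N\to[0,1]$ by

$$
\xi_X(n)=\sup_{u\in n}\bigl(m(u)\wedge X(u)\bigr).
$$

This function is represented by

$$
X^*(z)=\sup_u\bigl(m(u)\wedge R(u,z)\wedge R(z,u)\wedge X(u)\bigr).
$$

In the expression for $F(\xi)$ described at the end of §3, replace $\xi$ by $X^*$, the order by $R$, and each $\sup_n(\cdots)$ by $\sup_u(m(u)\wedge\cdots)$. The result is an operator $\Phi$ such that $\Phi(X)$ represents $F(\xi_X)$ for every $X$.

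By Lemma 4.2, some predicate $P$ is a copy of $\Phi(P)$. Suppose that $F(\xi_P)(n)$ is sharp. Then $P$ takes this value on the whole class $n$. Since $m$ attains $1$ on that class, $\xi_P(n)$ has the same value. So $\xi_P$ is a copy of $F(\xi_P)$, contradicting Lemma 3.1. ∎

*Proof of Theorem A.* Suppose that all instances of (Comp) have value at least $q>1/2$ in some structure. Choose an integer $n\ge1$ with $(n+1)/(2n+1)<q$. For every unary predicate $P$ definable with parameters, there is then an $a$ such that

$$
|(x\in a)-P(x)|\le\frac{n}{2n+1}\qquad\text{for all }x.
$$

Hence $E(x,a)=[(2n+1)(x\in a)-n]$ is universal, contradicting Theorem 2.1.

For sharpness, introduce an $n$-ary function symbol $t_\varphi$ for each $\in$-formula $\varphi(x,y_1,\dots,y_n)$, with $n\ge0$. Let $M$ be the set of closed terms in these symbols. For $A:M^2\to[0,1]$, let $\varphi^A$ be the function defined by $\varphi$ when $\in$ is interpreted as $A$.

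By induction on $\varphi$, the map $A\mapsto\varphi^A$ is Lipschitz in the uniform norms, with some constant $\ell_\varphi\ge1$. Put $\eta_\varphi=1/(2\ell_\varphi)$, and define

$$
\Theta(A)\bigl(x,t_\varphi(\mathbf b)\bigr)=\tfrac12+\eta_\varphi\bigl(\varphi^A(x,\mathbf b)-\tfrac12\bigr).
$$

Then $\Theta$ is a contraction of $[0,1]^{M\times M}$ with constant $1/2$, so it has a fixed point $A$. For this $A$ and all $x,\mathbf b$,

$$
\bigl|A(x,t_\varphi(\mathbf b))-\varphi^A(x,\mathbf b)\bigr|\le\frac{1-\eta_\varphi}{2}.
$$

So the instance of (Comp) for $\varphi$ has value at least $(1+\eta_\varphi)/2>1/2$. ∎

## 7. Arbitrary chains

Let $L$ be an implication chain. For $u\in L$, put

$$
\neg u=u\to0,\qquad Cu=\neg u\to u,\qquad Du=\neg(u\to\neg u).
$$

Then $\neg$ exchanges $0$ and $1$, while $C$ and $D$ fix both. If $u\le\neg u$, then $Du=0$. If $\neg u\le u$, then $Cu=1$. Since $L$ is a chain,

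$$
Du=0\quad\text{or}\quad Cu=1\qquad\text{for every }u\in L.\tag{6}
$$

Following Freyd [8], we use (6) to give each truth value a binary expansion.

**Lemma 7.1.** *There is a map $h:L\to[0,1]$ with $h(0)=0$ and $h(1)=1$ that has the following property. For all $0\le a<b\le1$, some composite $W$ of the maps $C$ and $D$ satisfies*

$$
h(u)\le a\ \Rightarrow\ Wu=0,\qquad\qquad h(u)\ge b\ \Rightarrow\ Wu=1.
$$

*Proof.* If $Du=0$, put $d(u)=0$ and $Tu=Cu$. Otherwise put $d(u)=1$ and $Tu=Du$. Define

$$
h(u)=\sum_{i\ge0}2^{-i-1}d(T^iu).
$$

Then $h(0)=0$, $h(1)=1$, and $2h(u)=d(u)+h(Tu)$.

If $d(u)=0$, then $h(Cu)=2h(u)$ and $h(Du)=0$. If $d(u)=1$, then $h(Du)=2h(u)-1$, and $h(Cu)=1$ by (6). In both cases,

$$
h(Cu)=[2h(u)],\qquad h(Du)=[2h(u)-1].
$$

Choose integers $n\ge1$ and $j$ with $a\le j/2^n<(j+1)/2^n\le b$. Following the $n$ binary digits of $j$ gives a composite $V$ of $C$ and $D$ with $h(Vu)=[2^nh(u)-j]$.

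If $h(v)=0$, then $Dv=0$, so $CDv=0$. If $h(v)=1$, then $h(Dv)=1$, so $d(Dv)=1$, and $CDv=1$ by (6). Therefore $W=CDV$ has the required property. ∎

*Proof of Theorem C.* By an *$L$-predicate* we mean a function $M^k\to L$ defined by a formula with parameters. An $L$-predicate $Q$ *separates* a function $f:M^k\to[0,1]$ *at $(a,b)$* if $Q=0$ wherever $f\le a$, and $Q=1$ wherever $f\ge b$. Let $\mathcal S$ be the family of functions that can be separated at every $(a,b)$ with $0\le a<b\le1$.

We claim that $\mathcal S$ is a system of predicates. It contains $0$ and $1$, and it is closed under the operations on variables. Three cases remain.

*Negation.* If $Q$ separates $f$ at $(1-b,1-a)$, then $\neg Q$ separates $1-f$ at $(a,b)$.

*Supremum.* If $Q$ separates $f$ at $(a,(a+b)/2)$, then $\exists x\,Q$ separates $\sup_x f$ at $(a,b)$.

*Truncated sum.* Let $f,g\in\mathcal S$, and choose $n$ with $4/n\le b-a$. For $0\le i<n$, let $P_i$ and $Q_i$ separate $f$ and $g$, respectively, at $(i/n,(i+1)/n)$. Put $P_{-1}=Q_{-1}=1$, and

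$$
Z=\bigvee_{\substack{-1\le i,j<n\\ i+j\ge na}}(P_i\wedge Q_j).
$$

At a point where $Z\ne0$, we have $f>i/n$ and $g>j/n$ for some $i+j\ge na$. So $f\oplus g>a$ there. At a point where $f\oplus g\ge b$, take $i=\lfloor nf\rfloor-1$ and $j=\lfloor ng\rfloor-1$. Then $P_i=Q_j=1$ and $i+j>nb-4\ge na$, so $Z=1$. Thus $Z$ separates $f\oplus g$ at $(a,b)$, and the claim is proved.

Now suppose that a formula $E$ as in Theorem C exists. By Lemma 7.1, $h\circ E\in\mathcal S$. Given a unary $f\in\mathcal S$, let $Q$ separate it at $(0,1)$. Choose $p\in M$ so that $E(\cdot,p)$ is a copy of $Q$. Then $h(E(\cdot,p))$ is a copy of $f$. So $h\circ E$ is universal in $\mathcal S$, contradicting Theorem 2.1. ∎

An *MTL-chain* is a bounded chain with a commutative monoid operation whose unit is $1$, together with an operation $\to$ such that $uv\le s$ if and only if $u\le(v\to s)$. Every nontrivial MTL-chain is an implication chain.

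We use the completeness theorem of Esteva and Godo [6]: *every consistent theory of* MTL∀ *in a countable language has a model over a nontrivial MTL-chain.* In such a model all formulas have values, and all axioms have value $1$. The corresponding theorems for BL∀ and Ł∀ are in [10, Ch. 5].

*Proof of Theorem B.* Suppose that (Comp) is consistent in MTL∀, and take such a model. Put

$$
E(x,a)=C\bigl((x\in a)^2\bigr),
$$

where powers are taken in the monoid.

Let $\varphi(x)$ be a formula with parameters, and let $e_a$ be the value of $\forall x\,(x\in a\leftrightarrow\varphi(x))$. By (Comp), $\sup_a e_a=1$. Multiplication preserves existing suprema, by residuation. So the products $e_{a_1}e_{a_2}e_{a_3}e_{a_4}$ have supremum $1$, and one of them is nonzero. Its largest factor $e=e_a$ satisfies $e^4\ne0$. Fix this $a$, take any $x$, and write $u$ for the value of $x\in a$.

If $\varphi(x)=1$, then $u\ge e$, so $u^2u^2\ne0$. Hence $u^2\not\le\neg(u^2)$. By linearity, $\neg(u^2)\le u^2$, and so $E(x,a)=1$.

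If $\varphi(x)=0$, then $ue=0$. Since $e^2\ne0$, we have $u<e$. Hence $u^2=0$, and so $E(x,a)=0$.

Thus $E(\cdot,a)$ is a copy of $\varphi$, contradicting Theorem C. ∎

### The T-scheme with a free variable

Let $M$ be any model of Peano arithmetic, standard or not. Take a language with symbols for the primitive recursive functions, and give the arithmetical atomic formulas their classical values. Write $\operatorname{sub}(e,v)$ for the code obtained by substituting the numeral for $v$ into the formula with code $e$.

**Corollary D.** *Let $L$ be an implication chain. There is no expansion of $M$ to an $L$-structure with a unary relation $\operatorname{Tr}$ such that*

$$
\operatorname{Tr}\bigl(\operatorname{sub}(\ulcorner\psi\urcorner,v)\bigr)=\psi(v)
$$

*for every formula $\psi(v)$ of the expanded language and every $v\in M$.*

*Proof.* Suppose that such an expansion exists. Use a primitive recursive pairing function $\langle\cdot,\cdot\rangle$ with projections $(\cdot)_0$ and $(\cdot)_1$, and put

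$$
E(x,a)=\operatorname{Tr}\bigl(\operatorname{sub}((a)_0,\langle x,(a)_1\rangle)\bigr).
$$

Every formula $\varphi(x)$ with parameters can be written as $\psi(\langle x,b\rangle)$, where $\psi$ has no parameters and $b\in M$. For $a=\langle\ulcorner\psi\urcorner,b\rangle$, we get $E(\cdot,a)=\varphi$. This contradicts Theorem C. ∎

No induction for formulas containing $\operatorname{Tr}$ is assumed. So in Łukasiewicz logic the T-scheme is satisfiable for sentences, by [12], but unsatisfiable for formulas with one free variable.

## References

1. A. Cantini, *The undecidability of Grišin's set theory*, Studia Logica 74 (2003), 345–368.
2. O. Caramello and A. C. Russo, *The Morita-equivalence between MV-algebras and abelian ℓ-groups with strong unit*, arXiv:1312.1272.
3. O. Caramello and A. C. Russo, *Lattice-ordered abelian groups and perfect MV-algebras: a topos-theoretic perspective*, arXiv:1409.4730.
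4. C. C. Chang, *The axiom of comprehension in infinite valued logic*, Math. Scand. 13 (1963), 9–30.
5. R. Cignoli, I. M. L. D'Ottaviano and D. Mundici, *Algebraic Foundations of Many-Valued Reasoning*, Kluwer, 2000.
6. F. Esteva and L. Godo, *Monoidal t-norm based logic: towards a logic for left-continuous t-norms*, Fuzzy Sets and Systems 124 (2001), 271–288.
7. J. E. Fenstad, *On the consistency of the axiom of comprehension in the Łukasiewicz infinite valued logic*, Math. Scand. 14 (1964), 65–74.
8. P. Freyd, *Algebraic real analysis*, Theory Appl. Categ. 20 (2008), 215–306.
9. V. N. Grišin, *Predicate and set-theoretic calculi based on logic without contractions*, Math. USSR Izv. 18 (1982), 41–59.
10. P. Hájek, *Metamathematics of Fuzzy Logic*, Kluwer, 1998.
11. P. Hájek, *On arithmetic in the Cantor–Łukasiewicz fuzzy set theory*, Arch. Math. Logic 44 (2005), 763–782.
12. P. Hájek, J. Paris and J. Shepherdson, *The liar paradox and fuzzy logic*, J. Symbolic Logic 65 (2000), 339–346.
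13. J. Hanson, *A metric set theory with a universal set*, arXiv:2302.02258.
14. M. D. Hirsch, C. H. Papadimitriou and S. A. Vavasis, *Exponential lower bounds for finding Brouwer fixed points*, J. Complexity 5 (1989), 379–416.
15. F. W. Lawvere, *Diagonal arguments and cartesian closed categories*, Lecture Notes in Math. 92, Springer, 1969, 134–145.
16. P. K. Lin and Y. Sternfeld, *Convex sets with the Lipschitz fixed point property are compact*, Proc. Amer. Math. Soc. 93 (1985), 633–639.
17. Moh Shaw-Kwei, *Logical paradoxes for many-valued systems*, J. Symbolic Logic 19 (1954), 37–40.
18. G. Restall, *Arithmetic and truth in Łukasiewicz's infinitely valued logic*, Logique et Analyse 36 (1993), 25–38.
19. T. Skolem, *Bemerkungen zum Komprehensionsaxiom*, Z. Math. Logik Grundlagen Math. 3 (1957), 1–17.
20. K. Terui, *On the consistency of naive set theories over substructural and fuzzy logics*, FSCD 2026, LIPIcs 378, Article 30.
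21. R. B. White, *The consistency of the axiom of comprehension in the infinite-valued predicate logic of Łukasiewicz*, J. Philos. Logic 8 (1979), 509–534.
22. S. Yatabe, *Comprehension contradicts to the induction within Łukasiewicz predicate logic*, Arch. Math. Logic 48 (2009), 265–268.
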